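\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\mM}{\mathsf{M}}
\newcommand{\mS}{\mathsf{S}}
\newcommand{\rc}{r_{\rm cut}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Stable atomistic polycrystals]{Existence of stable atomistic polycrystals by overlapping atomistic-to-continuum coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

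\begin{abstract}
We prove that planar polycrystals with small misorientations are stable equilibria of nonlinear, frame-indifferent atomistic energies. The grains may have any size and shape, subject to a bound on the length density of their boundaries. The boundaries may be infinite and aperiodic. Our hypothesis is that the stress-free lattice and its isolated dislocations are stable. We verify it for nearest-neighbor pair potentials on the triangular lattice, so that for these the result is unconditional. The proof couples one atomistic state per dislocation to a single continuum state across overlap regions, with estimates that are uniform in the number of dislocations.
\end{abstract}
\maketitle

\section*{Introduction}

A polycrystal consists of grains in which one lattice appears with different orientations. When neighboring orientations differ by a small angle $\theta$, the boundary between the grains is described as a row of dislocations with spacing of order $1/\theta$~\cite{RS}. Atomistic simulations of such boundaries take for granted that this structure relaxes to a local minimum of the energy. Whether such a local minimum exists is a basic question about the atomistic model. Global minimization does not answer it, since the perfect crystal has less energy.

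The mathematical work on polycrystals has concentrated on their energy. The Read--Shockley law has been studied in continuum and semi-discrete models~\cite{LL,FGS,GrT,ST} and in a lattice model of linear elasticity with slips~\cite{GT}. Interfacial energies have been derived for sticky discs~\cite{FKS}. These works do not construct stable equilibria of a smooth interatomic potential. Stationary grain boundaries are known for the Swift--Hohenberg equation~\cite{SW}, which is a continuum model.

The theory of atomistic equilibria has been developed for a bounded number of defects. The framework of~\cite{EOS} treats one point defect or one straight dislocation, and it leaves grain boundaries and infinitely many defects to future work. The result closest to ours is due to Hudson and Ortner~\cite{HO15}. They show that if one screw dislocation is stable in an anti-plane model, then so are $N$ of them, provided that their separation exceeds a threshold depending on $N$. See~\cite{HO14,ADGP} for related results in scalar models and~\cite{WPO} for finitely many defects in a periodic cell. A grain boundary is out of reach of such results. Its spacing is fixed by the angle, while the number of its dislocations is arbitrarily large or infinite. It also needs edge dislocations and a frame-indifferent energy, whose Hessian is not a sum of positive terms.

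In this paper we answer the question in two dimensions, for small angles. Theorem~\ref{th:main} shows that a continuum state with finitely or infinitely many well-separated dislocations lies close to a stable atomistic equilibrium. Theorem~\ref{th:poly} deduces that every small-angle pattern of grains whose boundaries have bounded length density is realized by a stable equilibrium. No periodicity or commensurability is required, and the threshold for the angle does not depend on the size of the grains. Both theorems assume that an isolated dislocation is stable, as in~\cite{EOS,HO15}. Theorem~\ref{th:hollow} proves this for a class of pair potentials. To our knowledge these are the first existence results for stable grain boundaries in a nonlinear, frame-indifferent atomistic model.

Our approach comes from the atomistic-to-continuum (AtC) method analyzed by Olson, Shapeev, Bochev and Luskin~\cite{OSBL}. There an atomistic and a continuum state solve their own equations independently, and virtual controls reduce their $H^1$ mismatch on an annular overlap. The mismatch is the consistency error. A norm equivalence, proved by passing to the linear Cauchy--Born system and using a Liouville property, shows that the two stable subproblems remain stable when coupled. In~\cite{OSBL} this approximates an equilibrium that is assumed to exist. We use it to construct one. We take one atomistic state for each dislocation, measure the mismatch modulo the lattice, and use the position of each core as its control. We prove the norm equivalence in a Morrey norm, in which an infinite row of small mismatches is still small.

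We borrow several other tools: the truncation of a core and its correction by an inverse function argument~\cite{EOS,HO15}, Shapeev's bond density identity~\cite{Sh}, the splitting of test functions by scale~\cite{LOSV}, the IMS localization formula~\cite{Si}, and Campanato's comparison argument~\cite{Gi}.

Section~\ref{s:form} introduces the models, builds the coupled configuration and states the results. Section~\ref{s:err} derives Theorem~\ref{th:main} from the norm equivalence, which is established in Section~\ref{s:norm}. Section~\ref{s:poly} treats polycrystals. Appendix~\ref{a:hollow} contains the proof of Theorem~\ref{th:hollow}, and Appendix~\ref{a:not} lists the notation.

\section{Problem Formulation}\label{s:form}

\subsection{Atomistic Model}

A \emph{configuration} is a set $Y\subset\R^2$ such that, for some $r_\pm>0$, distinct atoms are at least $r_-$ apart and every disc of radius $r_+$ contains an atom. Its formal energy is
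\[
\calE(Y)=\sum_{y\in Y}\Phi\big((Y-y)\setminus\{0\}\big).
\]

\begin{assumption}\label{A1}
The site energy $\Phi(S)$ depends only on $S\cap B_{\rc}(0)$ and is unchanged when $S$ is rotated. For finite $S$ it is a ${\rm C}^3$ function of the positions of the distinct, nonzero points of $S$.
\end{assumption}

The atoms are indistinguishable, and the cut-off acts on their actual positions. For a displacement $v:Y\to\R^2$ we write $Y+v:=\{y+v(y):y\in Y\}$. With $r_*:=3\rc+10r_+$ we set
\[
Dv(y):=\big(v(y')-v(y)\big)_{y'\in Y,\ |y'-y|\le r_*},\qquad
\|Dv\|_U^2:=\sum_{y\in Y\cap U}|Dv(y)|^2,
\]
and we omit $U$ when it is the plane. The variations $\langle\delta\calE(Y),w\rangle$ and $\langle\delta^2\calE(Y)v,w\rangle$ are finite sums if $w$ has finite support. We call $Y$ a \emph{stable equilibrium} if there is $\gamma>0$ such that
\begin{equation}\label{stable}
\langle\delta\calE(Y),v\rangle=0\quad\text{and}\quad
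\langle\delta^2\calE(Y)v,v\rangle\ge\gamma\|Dv\|^2
\quad\text{for all finitely supported }v.
\end{equation}

We will use three elementary properties of configurations.
\begin{description}
\item[P.1] Two atoms at distance $t$ are joined by a chain of $O(1+t)$ atoms which follows the segment between them in steps of length at most $3r_+$. Hence enlarging $r_*$, or relabeling the atoms by a bi-Lipschitz bijection between configurations, changes $\|Dv\|$ by a bounded factor.
\item[P.2] Let $(\zeta_y)_{y\in Y}$ be a smooth partition of unity with $\supp\zeta_y\subset B_{2r_+}(y)$ and uniformly bounded gradients, and set $Iv:=\sum_y\zeta_yv(y)$. Then $|Iv(x)-v(y)|+|\nabla Iv(x)|\lesssim|Dv(y)|$ for $|x-y|\le r_+$. Hence the Poincar\'e and Friedrichs inequalities on discs and annuli hold for displacements, once the domain of $Dv$ is enlarged by a bounded amount.
\item[P.3] If $\|Dv\|_\infty$ is small, then $v$ has a small Lipschitz constant and $Y+v$ is a configuration. The site energy of $y+v(y)$ is then a function of $Dv(y)$ with bounded derivatives up to third order.
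\end{description}
By {\bf P.3}, the inequality in~\eqref{stable} persists, with a smaller constant, under displacements with small $\|Dv\|_\infty$. In particular, a stable equilibrium has strictly less energy than all its finitely supported perturbations of this kind.

\subsection{Continuum Model}

Let $\Lambda$ be a Bravais lattice with unit cell area, and let $\calR:=\{\rho\in\Lambda:0<|\rho|\le2\rc\}$. We write $V(g):=\Phi(\{g_\rho:\rho\in\calR\})$, with partial derivatives $V_\rho$ and $V_{\rho\varsigma}$. The Cauchy--Born energy density is $W(F):=V\big((F\rho)_{\rho\in\calR}\big)$.

\begin{assumption}\label{A2}
The lattice $\Lambda$ is a stable equilibrium, and $W'(\Id)=0$.
\end{assumption}

Set $\bbC:=W''(\Id)$ and $\calC(\chi,\chi'):=\int\bbC\nabla\chi:\nabla\chi'$. Testing~\eqref{stable} with slowly varying displacements gives the Legendre--Hadamard condition (see~\cite{HO12}), that is,
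\begin{equation}\label{LH}
\calC(\chi,\chi)\gtrsim\|\nabla\chi\|_{L^2}^2\quad\text{for compactly supported }\chi\in H^1(\R^2;\R^2).
\end{equation}
As a function of the inverse deformation gradient $\beta$, the Cauchy stress is
\[
\Sigma(\beta):=\det\beta\;W'(\beta^{-1})\,\beta^{-\top}.
\]
It is ${\rm C}^2$ near $\Id$, it vanishes on rotations, and $\Sigma(\Id-G)=\bbC G+O(|G|^2)$. In particular $\bbC$ annihilates skew matrices.

We describe dislocated lattices in Eulerian variables. A \emph{phase} on an open set $U$ is a ${\rm C}^2$ map $\psi:U\to\R^2/\Lambda$ with $|\nabla\psi-\Id|\le1/10$. On any disc in $U$ it lifts to a bi-Lipschitz map into $\R^2$, so that $\psi^{-1}(0)$ is locally a deformed copy of $\Lambda$. Suppose that $Y\cap U=\psi^{-1}(0)$ and that $y\in Y$ lies well inside $U$. For $\rho\in\calR$ we define the neighbor $y^\rho$ by $\psi(y^\rho)=\psi(y)+\rho$ in a local lift. The site energy of $y$ is then $V\big((y^\rho-y)_{\rho\in\calR}\big)$.

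For $b\in\R^2$ let $G_b$ be the Volterra field. It is the matrix field, smooth away from $0$ and homogeneous of degree $-1$, that solves
\[
\curl G_b=b\,\delta_0,\qquad\Div\bbC G_b=0\qquad\text{in the sense of distributions on }\R^2.
\]
Here $\curl G:=\partial_1Ge_2-\partial_2Ge_1$. The field is obtained from~\eqref{LH} by Fourier transformation, and it is linear in $b$. For $b\in\Lambda$ we fix $\psi_b:\R^2\setminus\{0\}\to\R^2/\Lambda$ with $\nabla\psi_b=\Id-G_b$, taking $\psi_0(x)=x$.

\subsection{Isolated Dislocations}

A \emph{stable dislocation} with Burgers vector $b\in\Lambda$ is a stable equilibrium of the form $Y_b=Z_b+u_b$. Here $Z_b$ is a configuration that agrees with $\psi_b^{-1}(0)$ outside some disc, the map $z\mapsto z+u_b(z)$ is injective, and $\|Du_b\|<\infty$. This is the notion of~\cite{EOS}, written in Eulerian variables. The lattice itself is a stable dislocation with $b=0$.

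\begin{assumption}\label{A3}
A finite set $\calB\subset\Lambda$ with $0\in\calB$ is given, together with a stable dislocation $Y_b$ for each $b\in\calB$.
\end{assumption}

\begin{theorem}[Pair Potentials]\label{th:hollow}
Let $\Lambda$ be the triangular lattice with spacing $a$, and let $\Phi(S)=\frac12\sum_{z\in S}p(|z|)$. Suppose that $p\in{\rm C}^3(0,\infty)$, that $p'(a)=0<p''(a)$, and that $p=0$ on $[\rc,\infty)$ with $\rc<\sqrt3\,a$. Then Assumptions~\ref{A1} and~\ref{A2} hold, and every $b\in\Lambda$ is the Burgers vector of a stable dislocation.
\end{theorem}

A \emph{cut-off between the radii} $r<r'$ is a smooth radial function with values in $[0,1]$ that equals $1$ on $B_r$, is supported in $B_{r'}$, and has $k$th derivatives of size $O((r'-r)^{-k})$. We measure the tails of the cores by
\[
\tau(R):=\max_{b\in\calB}\|Du_b\|_{\{|z|\ge R/4\}},
\]
which tends to $0$ as $R\to\infty$.

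\begin{lemma}[Truncated Cores]\label{l:trunc}
For large $R$ and $b\in\calB$ there is a configuration $Y_b^R=Y_b+w$, with $\|Dw\|\lesssim\tau(R)$, that agrees with $\psi_b^{-1}(0)$ outside $B_R(0)$. For finitely supported $v$ it satisfies
\begin{equation}\label{trunc}
|\langle\delta\calE(Y_b^R),v\rangle|\lesssim\tau(R)\|Dv\|,\qquad
\langle\delta^2\calE(Y_b^R)v,v\rangle\gtrsim\|Dv\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $Du_b\to0$ at infinity, {\bf P.1} gives $|u_b(z)-u_b(z')|\le\epsilon|z-z'|+C_\epsilon$ for every $\epsilon>0$. Thus $z\mapsto z+u_b(z)$ is bi-Lipschitz from $Z_b$ onto $Y_b$. Let $\eta$ be a cut-off between $R/2$ and $3R/4$, let $c$ be the mean of $u_b$ over the annulus between these radii, and set $Y_b^R:=Z_b+\eta(u_b-c)$. The atoms that move are displaced by $o(R)$, so they stay in $B_R(0)$. The displacement from $Y_b$ is $w=-c-(1-\eta)(u_b-c)$, and the Poincar\'e inequality on the annulus gives $\|Dw\|\lesssim\tau(R)$. Now~\eqref{trunc} follows from~\eqref{stable} and {\bf P.3}.
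\end{proof}

\subsection{The AtC Coupled Configuration}\label{s:glue}

A \emph{continuum state} consists of a nonempty, finite or countable set $X=\{x_j\}\subset\R^2$, Burgers vectors $b_j\in\calB$, and a field $G\in{\rm C}^1(\R^2\setminus X;\R^{2\times2})$. We write $d(x):=\dist(x,X)$. The state is \emph{$(A,L)$-admissible} if it has the following properties.
\begin{description}
\item[S.1] The points $x_j$ are at least $L$ apart, and a disc of radius $r\ge L$ contains at most $Ar/L$ of them.
\item[S.2] We have $\curl G=\sum_jb_j\delta_{x_j}$ and $|G|\le A(d^{-1}+L^{-1})$. Moreover, $|G-G_{b_j}(\cdot-x_j)|\le A/L$ on $B_{L/2}(x_j)$.
\item[S.3] There is $\sigma\in L^1_{\rm loc}(\R^2;\R^{2\times2})$ with $\Div\sigma=0$ such that
\[
|\Sigma(\Id-G)-\sigma|+|\nabla G|\le A\,d^{-1}(d^{-1}+L^{-1})\quad\text{where }d\ge L^{1/4}.
\]
\end{description}
For example, any $N$ dislocations that are $L$ apart form an admissible state, with $G=\sum_jG_{b_j}(\cdot-x_j)$, $\sigma=\bbC G$ and $A=CN^2$. Section~\ref{s:poly} produces states for which $A$ does not grow with the number of dislocations.

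\begin{remark}
From here on $L$ is large. The constants implied by $\lesssim$ and $O(\cdot)$, and the radii $r_\pm$, may depend on $\Phi$, $\Lambda$, the cores $Y_b$ and $A$. They depend neither on $L$ nor otherwise on the state.
\end{remark}

Fix an admissible state, and set
\[
R:=L^{1/8},\qquad s:=R^4=L^{1/2}.
\]
Since all $b_j$ lie in $\Lambda$, there is $\psi:\R^2\setminus X\to\R^2/\Lambda$ with $\nabla\psi=\Id-G$. By {\bf S.2}, the difference $\psi-\psi_{b_j}(\cdot-x_j)$ lifts to a function $k_j:B_{L/2}(x_j)\to\R^2$ with Lipschitz constant $A/L$. We choose the lift so that $\kappa_j:=k_j(x_j)$ satisfies $|\kappa_j|\lesssim1$.

The $j$th atomistic state is the translate $x_j'+Y_{b_j}^R$, and $x_j'$ is its \emph{virtual control}. We take $x_j':=x_j-\kappa_j$, which cancels the leading part of the mismatch between the two states. Indeed, for $R<|x-x_j|<L/2$ the mismatch $\psi_{b_j}(x-x_j')-\psi(x)$ has the lift
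\[
m_j(x):=k_j(x_j)-k_j(x)-\int_0^1G_{b_j}(x-x_j+t\kappa_j)\kappa_j\,dt.
\]
Using $s/L=1/s$, and {\bf S.3} for the second derivatives, we find
\begin{equation}\label{mismatch}
s^{-1}|m_j|+|\nabla m_j|+|\nabla^2m_j|\lesssim s^{-2}
\quad\text{on the overlap }\{s/8\le|x-x_j|\le2s\}.
\end{equation}
The $H^1$ seminorm of the mismatch on each overlap is therefore $O(L^{-1/2})$.

Let $\eta_j$ be a cut-off about $x_j$ between $s$ and $2s$, and set $\hat\psi:=\psi+\sum_j\eta_jm_j$ on $U:=\{d>2R\}$. This is a phase with
\begin{equation}\label{small}
|\nabla\hat\psi-\Id|\lesssim1/R,
\end{equation}
and it equals $\psi_{b_j}(\cdot-x_j')$ on $U\cap B_s(x_j)$. By Lemma~\ref{l:trunc}, the two requirements
\begin{equation}\label{Yhat}
\hat Y\cap U=\hat\psi^{-1}(0),\qquad
\hat Y\cap B_s(x_j)=(x_j'+Y_{b_j}^R)\cap B_s(x_j)\quad\text{for all }j
\end{equation}
are compatible. They define the \emph{coupled configuration} $\hat Y$.

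We measure displacements of $\hat Y$ in the Morrey norm
\[
\|v\|_M:=\sup_{x\in\R^2,\ r\ge L}(L/r)^{3/4}\|Dv\|_{B_r(x)},
\]
which vanishes only on constants and dominates $\|Dv\|_\infty$. Our main results are the following two theorems.

\begin{theorem}[Existence and Error Estimate]\label{th:main}
Suppose that Assumptions~\ref{A1}--\ref{A3} hold. For every $A$ there is $L^*$ such that, for every $(A,L)$-admissible state with $L\ge L^*$, the coupled configuration has a displacement $v$ for which $\hat Y+v$ is a stable equilibrium and
\begin{equation}\label{error}
\|v\|_M\lesssim\tau(L^{1/8})+L^{-1/2}.
\end{equation}
The constant $\gamma$ in~\eqref{stable} is independent of $L$ and of the state.
\end{theorem}

Let $Q_\alpha$ be the rotation through the angle $\alpha$. An \emph{$(A_0,\theta)$-polycrystal} consists of a nonempty closed set $\Gamma\subset\R^2$ and a measurable map $\alpha:\R^2\to[-\theta,\theta]$ that is constant on each component of $\R^2\setminus\Gamma$. We require that, for $r\ge1/\theta$, the part of $\Gamma$ in any disc of radius $r$ can be covered by $A_0\theta r$ discs of radius $1/\theta$. This holds with $A_0=CN$ if $\Gamma$ is a union of $N$ lines, rays, segments or convex curves, whatever their size and position.

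\begin{theorem}[Stable Polycrystals]\label{th:poly}
Suppose that Assumptions~\ref{A1}--\ref{A3} hold and that every vector of $\Lambda$ is a sum of elements of $\calB$. For every $A_0$ there are $\theta^*,A,C>0$ with the following property. Each $(A_0,\theta)$-polycrystal with $\theta\le\theta^*$ has an $(A,L)$-admissible state to which Theorem~\ref{th:main} applies, where $L$ is a fixed multiple of $1/\theta$ and $X$ lies within $C/\theta$ of $\Gamma$. The resulting stable equilibrium $\hat Y+v$ has orientation $\alpha$: if $t:=\dist(x,\Gamma)\ge C/\theta$, then
\begin{equation}\label{orient}
\frac1{t^2}\sum_{y\in\hat Y\cap B_{t/2}(x)}\ \sum_{\rho\in\calR}
\big|y^\rho+v(y^\rho)-y-v(y)-Q_{\alpha(x)}\rho\big|^2\lesssim\theta^2(\theta t)^{-1/2}.
\end{equation}
\end{theorem}

Thus, deep inside a grain, the root mean square deviation from the prescribed rotated lattice is much smaller than $\theta$. The coercivity in~\eqref{stable} shows that the grains are bonded to each other. By Theorem~\ref{th:hollow}, all hypotheses hold for the pair potentials described there, with $\calB$ consisting of $0$ and the six shortest lattice vectors.

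\section{Error Analysis}\label{s:err}

For a linear functional $f$ on the finitely supported displacements of $\hat Y$, let $\|f\|_*$ be the smallest constant such that
\[
|\langle f,w\rangle|\le\|f\|_*\,(r/L)^{3/4}\|Dw\|
\quad\text{whenever $w$ is supported in a disc of radius }r\ge L.
\]
We write $H:=\delta^2\calE(\hat Y)$. The following result is proved in Section~\ref{s:norm}.

\begin{theorem}[Norm Equivalence]\label{th:norm}
For large $L$ the following hold.
\begin{enumerate}
\item[(i)] $\langle Hv,v\rangle\gtrsim\|Dv\|^2$ for all finitely supported $v$.
\item[(ii)] $\|Hv\|_*\lesssim\|v\|_M\lesssim\|Hv\|_*$ whenever $\|v\|_M<\infty$.
\item[(iii)] Every $f$ with $\|f\|_*<\infty$ equals $Hv$ for some $v$ with $\|v\|_M<\infty$.
\end{enumerate}
\end{theorem}

\subsection{Summation on a Dislocated Lattice}

We write $g^\sharp(y)$ for the supremum of $|g|$ over a disc about $y$. The radius of this disc is bounded, and it may increase from one inequality to the next.

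Triangulate $\Lambda$ by cutting every cell along the same diagonal. A phase $\psi$ pulls this triangulation back to one with curved triangles $T$. Let $Pv$ be the nodal interpolant that has the form $\mM_T\psi+{\rm const}$ on each $T$, where $\mM_T$ is a constant matrix. It does not depend on the choice of lifts.

\begin{lemma}[Summation]\label{l:sum}
Let $\psi$ be a phase on $U$ with $Y\cap U=\psi^{-1}(0)$, let $\rho\in\calR$, and set $q_\rho:=\det\nabla\psi\,(\nabla\psi)^{-1}\rho$. Let $t\in{\rm C}^1(\R^2;\R^2)$ vanish within a sufficiently large fixed distance of $\R^2\setminus U$. If $t$ or $v$ has bounded support, then
\begin{align}
\Big|\sum_yt(y)\cdot\big(v(y^\rho)-v(y)\big)-\int t\cdot(\nabla Pv\,q_\rho)\Big|
&\lesssim\sum_T\sup_T(\nabla t)^\sharp\,|\mM_T|,\label{sumP}\\
\Big|\sum_yt(y)\cdot\big(v(y^\rho)-v(y)\big)-\int t\cdot(\nabla Iv\,q_\rho)\Big|
&\lesssim\sum_y(\nabla t)^\sharp(y)\,|Dv(y)|.\label{sumI}
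\end{align}
\end{lemma}

\begin{proof}
Let $\omega_T(y)$ be the fraction of the segment from $\psi(y)$ to $\psi(y)+\rho$ that lies in $\psi(T)$. A piece lying on an edge is shared equally by the two adjacent triangles. Then
\[
v(y^\rho)-v(y)=\sum_T\omega_T(y)\mM_T\rho.
\]
By translation invariance, $\sum_y\omega_T(y)$ is the fraction of $[0,\rho]$ that lies in lattice translates of $\psi(T)$. The reflection $\xi\mapsto\rho-\xi$ preserves this segment and exchanges the two classes of triangles. Hence $\sum_y\omega_T(y)=1/2$, which is the bond density identity of~\cite{Sh}.

On the other hand, $\nabla Pv\,q_\rho=\det\nabla\psi\,\mM_T\rho$ on $T$, and $\int_T\det\nabla\psi=1/2$. Choose a point $x_T$ in each $T$. Both terms on the left of~\eqref{sumP} then equal $\frac12\sum_Tt(x_T)\cdot\mM_T\rho$ up to the stated error.

The Piola identity gives $\Div q_\rho=0$, so that
\[
\int t\cdot\big(\nabla(Pv-Iv)\,q_\rho\big)=-\int(\nabla t\,q_\rho)\cdot(Pv-Iv).
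\]
Both $|Pv-Iv|$ and $|\mM_T|$ are bounded by a multiple of $|Dv|$ at nearby atoms. This proves~\eqref{sumI}.
\end{proof}

\subsection{Consistency}

\begin{theorem}[Consistency Error]\label{th:cons}
For large $L$ we have $\|\delta\calE(\hat Y)\|_*\lesssim\tau(R)+L^{-1/2}$.
\end{theorem}

\begin{proof}
Let $w$ be supported in $B_r(x)$ with $r\ge L$. Let $\chi_j$ be a cut-off about $x_j$ between $s/2$ and $3s/4$, and let $c_j$ be the mean of $w$ over $\hat Y\cap B_s(x_j)$. Set
\[
w_j:=\chi_j(w-c_j),\qquad w^{\rm c}:=w-\sum_jw_j.
\]
The Poincar\'e inequality gives $\|Dw_j\|\lesssim\|Dw\|_{B_{2s}(x_j)}$, and hence $\|Dw^{\rm c}\|\lesssim\|Dw\|$. By {\bf S.1}, only $O(r/L)$ of the $w_j$ are nonzero. From~\eqref{Yhat}, \eqref{trunc} and the Cauchy--Schwarz inequality we obtain
\begin{equation}\label{cons1}
\sum_j|\langle\delta\calE(\hat Y),w_j\rangle|\lesssim\tau(R)(r/L)^{1/2}\|Dw\|.
\end{equation}

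The displacement $w^{\rm c}$ is supported in $B_{3r}(x)$ and is constant on each $B_{s/2}(x_j)$. Thus only sites with $d\ge s/3$ contribute to $\langle\delta\calE(\hat Y),w^{\rm c}\rangle$. At these sites
\[
y^\rho-y=F(y)\rho+O\big((\nabla^2\hat\psi)^\sharp(y)\big),\qquad F:=(\nabla\hat\psi)^{-1}.
\]
We apply~\eqref{sumI} with $t_\rho:=V_\rho\big((F\varsigma)_{\varsigma\in\calR}\big)$, cut off in $\{s/8\le d\le s/4\}$, where $Dw^{\rm c}$ vanishes. We have $\sum_\rho t_\rho\otimes q_\rho=\Sigma(\nabla\hat\psi)$ on $\{d\ge s/4\}$, and $\int\sigma:\nabla Iw^{\rm c}=0$. Therefore
\[
\langle\delta\calE(\hat Y),w^{\rm c}\rangle
=\int\big(\Sigma(\nabla\hat\psi)-\sigma\big):\nabla Iw^{\rm c}
+O\Big(\sum_y(\nabla^2\hat\psi)^\sharp(y)|Dw^{\rm c}(y)|\Big).
\]
By {\bf S.3} and the mismatch estimate~\eqref{mismatch},
\[
|\Sigma(\nabla\hat\psi)-\sigma|+(\nabla^2\hat\psi)^\sharp\lesssim g:=d^{-1}(d^{-1}+L^{-1})\quad\text{on }\{d\ge s/4\}.
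\]
A point of $B_{4r}(x)$ either has $d\ge r$, or it lies within distance $r$ of one of the $O(r/L)$ points of $X\cap B_{5r}(x)$. Consequently
\[
\int_{B_{4r}(x)\cap\{d\ge s/4\}}g^2
\lesssim\frac1{L^2}+\frac rL\Big(\frac1{s^2}+\frac{\log(4r/s)}{L^2}\Big)
\lesssim\frac1L\Big(\frac rL\Big)^{3/2}.
\]
This gives $|\langle\delta\calE(\hat Y),w^{\rm c}\rangle|\lesssim L^{-1/2}(r/L)^{3/4}\|Dw\|$. Adding~\eqref{cons1} completes the proof.
\end{proof}

\subsection{Error Estimate}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Displacements with finite Morrey norm, taken modulo constants, form a Banach space. On a small ball of this space define
\[
N(v):=\delta\calE(\hat Y+v)-\delta\calE(\hat Y)-Hv.
\]
By {\bf P.3},
\[
|\langle N(v)-N(v'),w\rangle|\lesssim\big(\|Dv\|_\infty+\|Dv'\|_\infty\big)\sum_y|D(v-v')(y)|\,|Dw(y)|.
\]
Since $\|Dv\|_\infty\le\|v\|_M$, it follows that
\[
\|N(v)-N(v')\|_*\lesssim\big(\|v\|_M+\|v'\|_M\big)\|v-v'\|_M.
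\]
By Theorem~\ref{th:norm}(ii) and (iii), $H$ has a uniformly bounded inverse. By Theorem~\ref{th:cons}, the map $v\mapsto-H^{-1}\big(\delta\calE(\hat Y)+N(v)\big)$ is then, for large $L$, a contraction of a ball of radius $C(\tau(R)+L^{-1/2})$. Its fixed point satisfies $\delta\calE(\hat Y+v)=0$ and~\eqref{error}. Stability follows from Theorem~\ref{th:norm}(i) and {\bf P.3}.
\end{proof}

\section{Norm Equivalence}\label{s:norm}

We split a displacement into a slow part, which is governed by the continuum model, and a fast part, which is governed by the atomistic subproblems. The splitting uses two intermediate lengths,
\[
\ell:=R^2,\qquad K:=R^3,\qquad\text{so that}\quad R\ll\ell\ll K\ll s.
\]

\subsection{Reduction to the Subproblems}

Fix an even, nonnegative $\phi\in{\rm C}^\infty_0(B_1)$ with integral one and nonnegative Fourier transform, for instance the convolution square of a narrower mollifier. Then $0\le\hat\phi\le1$. Let $\phi_\ell:=\ell^{-2}\phi(\cdot/\ell)$. For a displacement $v$ of $\hat Y$ we define
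\[
\bar v:=\phi_\ell*Iv,\qquad w:=v-\bar v|_{\hat Y}.
\]
Functions on the plane are identified with their restrictions to $\hat Y$.

For $\chi\in H^1_{\rm loc}$, the Cauchy--Schwarz inequality shows that $\varphi=\phi_\ell*\chi$ satisfies
\begin{equation}\label{moll}
(\nabla\varphi)^\sharp(y)+\ell(\nabla^2\varphi)^\sharp(y)\lesssim\ell^{-1}\|\nabla\chi\|_{L^2(B_{2\ell}(y))}.
\end{equation}
We combine this with {\bf P.2} and the standard bound for $Iv-\phi_\ell*Iv$. For concentric discs with $r\ge L$, and also for the whole plane, we obtain
\begin{gather}
\|\nabla\bar v\|_{L^2(B_r)}+\ell\|\nabla^2\bar v\|_{L^2(B_r)}+\|D\bar v\|_{B_r}+\|Dw\|_{B_r}+\ell^{-1}\|w\|_{\ell^2(B_r)}
\lesssim\|Dv\|_{B_{2r}},\label{split1}\\
\|D\bar v\|_{B_r}\lesssim\|\nabla\bar v\|_{L^2(B_{2r})}+\ell^{-1}\|Dv\|_{B_{2r}}.\label{split2}
\end{gather}
We will also use the product rule
\begin{equation}\label{prod}
D(\eta w)(y)=\eta(y)Dw(y)+O\big((\nabla\eta)^\sharp(y)\,w^\sharp(y)\big).
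\end{equation}

\begin{lemma}[Atomistic Subproblems]\label{l:local}
If $z$ is supported in a disc of radius $K$, then $\langle Hz,z\rangle\gtrsim\|Dz\|^2$.
\end{lemma}

\begin{proof}
Suppose first that the center of the disc is within $s/2$ of some $x_j$. Then $\hat Y$ agrees with $x_j'+Y_{b_j}^R$ on the concentric disc of radius $2K$, and~\eqref{trunc} applies. Otherwise that larger disc lies in $U$. A lift of $\hat\psi$ maps its atoms bijectively onto a piece of $\Lambda$, and by~\eqref{small} it changes the vectors between neighbors by $O(1/R)$. The claim then follows from Assumption~\ref{A2} and {\bf P.3}.
\end{proof}

\begin{lemma}[Continuum Subproblem]\label{l:cont}
For every displacement $v$ and every compactly supported $\chi\in H^1(\R^2;\R^2)$,
\begin{equation}\label{cont}
\big|\langle Hv,\phi_\ell*\chi\rangle-\calC(\phi_\ell*\chi,Iv)\big|
\lesssim R^{-1}\|\nabla\chi\|_{L^2}\|Dv\|_{\supp\chi+B_{2\ell}}.
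\end{equation}
Moreover, $\calC(\phi_\ell*\chi,Iv)=\calC(\chi,\bar v)$.
\end{lemma}

\begin{proof}
The last identity holds because $\phi$ is even. Let $\varphi:=\phi_\ell*\chi$. Let $\eta$ vanish for $d\le3R$ and equal $1$ for $d\ge4R$, with $|\nabla\eta|\lesssim1/R$. Set
\[
t_\rho:=\eta\sum_{\varsigma\in\calR}V_{\rho\varsigma}\,\nabla\varphi\,\varsigma,
\]
where the second derivatives are evaluated at the undeformed lattice. Then $\sum_\rho t_\rho\otimes\rho=\eta\,\bbC\nabla\varphi$. By~\eqref{small}, the contribution of a site $y$ to $\langle Hv,\varphi\rangle$ is
\[
\sum_\rho t_\rho(y)\cdot\big(v(y^\rho)-v(y)\big)+O\big(e(y)|Dv(y)|\big),\qquad
e:=(\nabla^2\varphi)^\sharp+\big(R^{-1}+\mathbf 1_{\{d\le5R\}}\big)(\nabla\varphi)^\sharp.
\]
We have $(\nabla t_\rho)^\sharp\lesssim e$ and $q_\rho=\rho+O(1/R)$. Hence~\eqref{sumI} bounds the left-hand side of~\eqref{cont} by a multiple of $\sum_ye(y)|Dv(y)|$.

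A disc of radius $2\ell$ contains $O(\ell^2)$ atoms, and only $O(R^2)$ of them have $d\le5R$. Therefore~\eqref{moll} gives
\[
\sum_ye(y)^2\lesssim\big(\ell^{-2}+R^{-2}+R^2\ell^{-2}\big)\|\nabla\chi\|_{L^2}^2\lesssim R^{-2}\|\nabla\chi\|_{L^2}^2.
\]
Since $e$ vanishes outside $\supp\chi+B_{2\ell}$, this proves~\eqref{cont}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:norm}}

\subsubsection*{Step 1: Coercivity}
Let $v$ have finite support. Since $H$ is symmetric,
\begin{equation}\label{three}
\langle Hv,v\rangle=2\langle Hv,\bar v\rangle-\langle H\bar v,\bar v\rangle+\langle Hw,w\rangle.
\end{equation}
We apply~\eqref{cont} with $\chi=Iv$, first to $v$ and then to $\bar v$. Up to errors $O(R^{-1}\|Dv\|^2)$, this gives $\langle Hv,\bar v\rangle=\calC(\bar v,Iv)$ and $\langle H\bar v,\bar v\rangle=\calC(\bar v,I\bar v)$. An integration by parts, \eqref{moll} and~\eqref{split1} give
\[
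|\calC(\bar v,I\bar v-\bar v)|\lesssim\|\nabla^2\bar v\|_{L^2}\|I\bar v-\bar v\|_{L^2}\lesssim\ell^{-1}\|Dv\|^2.
\]
By Plancherel's theorem, the Legendre--Hadamard condition and $0\le\hat\phi\le1$, we have $\calC(\bar v,Iv)\ge\calC(\bar v,\bar v)$. Using~\eqref{LH}, we conclude that
\begin{equation}\label{slow}
2\langle Hv,\bar v\rangle-\langle H\bar v,\bar v\rangle\ge c\|\nabla\bar v\|_{L^2}^2-CR^{-1}\|Dv\|^2.
\end{equation}

Next choose functions $\eta_k$ with $\sum_k\eta_k^2=1$ and $|\nabla\eta_k|\lesssim1/K$, supported in discs of radius $K$ with bounded overlap. By~\eqref{prod} and~\eqref{split1},
\[
\Big|\langle Hw,w\rangle-\sum_k\langle H\eta_kw,\eta_kw\rangle\Big|
+\Big|\|Dw\|^2-\sum_k\|D(\eta_kw)\|^2\Big|\lesssim\frac\ell K\|Dv\|^2.
\]
Since $\ell/K=1/R$, Lemma~\ref{l:local} yields
\[
\langle Hw,w\rangle\ge c\|Dw\|^2-CR^{-1}\|Dv\|^2.
\]
Finally, \eqref{split2} gives $\|Dv\|\lesssim\|Dw\|+\|\nabla\bar v\|_{L^2}+\ell^{-1}\|Dv\|$. Together with~\eqref{three} and~\eqref{slow}, this proves (i) for large $R$.

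\subsubsection*{Step 2: The Morrey estimate}
The first inequality in (ii) is the Cauchy--Schwarz inequality. For the second, let $m:=\|v\|_M<\infty$ and $f:=Hv$. Fix $r\ge L$ and a common center for all discs below. Let $\Theta\ge4$ be a parameter, on which the implied constants in this step do not depend.

We begin with the slow part. For $\chi\in H^1_0(B_{\Theta r})$, the function $\phi_\ell*\chi$ is supported in $B_{2\Theta r}$, and $\|D(\phi_\ell*\chi)\|\lesssim\|\nabla\chi\|_{L^2}$ by~\eqref{moll}. Lemma~\ref{l:cont} therefore gives
\[
|\calC(\chi,\bar v)|\lesssim\big(\|f\|_*+m/R\big)(\Theta r/L)^{3/4}\|\nabla\chi\|_{L^2}.
\]
Let $\chi$ be the $\calC$-orthogonal projection of $\bar v$ onto $H^1_0(B_{\Theta r})$. By~\eqref{LH},
\[
\|\nabla\chi\|_{L^2}\lesssim\big(\|f\|_*+m/R\big)(\Theta r/L)^{3/4}.
\]
The remainder $z:=\bar v-\chi$ solves $\Div\bbC\nabla z=0$ in $B_{\Theta r}$. The interior estimate for constant coefficient systems~\cite{Gi} and~\eqref{split1} give
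\[
\|\nabla z\|_{L^2(B_{2r})}\lesssim\Theta^{-1}\|\nabla z\|_{L^2(B_{\Theta r})}
\lesssim\Theta^{-1}\|\nabla\bar v\|_{L^2(B_{\Theta r})}\lesssim\Theta^{-1/4}m\,(r/L)^{3/4}.
\]
We add these two bounds, use~\eqref{split2}, and take the supremum over all discs. The result is
\begin{equation}\label{Mslow}
\|\bar v\|_M\lesssim\Theta^{-1/4}m+\Theta\big(\|f\|_*+m/R\big).
\end{equation}

For the fast part, let $\eta$ be a cut-off between $2r$ and $3r$. By (i), \eqref{prod} and~\eqref{split1},
\[
\|Dw\|_{B_r}^2\lesssim\langle H\eta w,\eta w\rangle\le\langle Hw,\eta^2w\rangle+C\frac\ell r\,m^2(r/L)^{3/2},
\]
and $\|D(\eta^2w)\|\lesssim m(r/L)^{3/4}$. Since $Hw=f-H\bar v$ and $\ell/r\le1/R$, we obtain
\[
\|w\|_M^2\lesssim\big(\|f\|_*+\|\bar v\|_M+m/R\big)m.
\]
By~\eqref{split1} we have $\|\bar v\|_M\lesssim m$. Thus $m^2\le2\|w\|_M^2+2\|\bar v\|_M^2$ obeys the same bound. Inserting~\eqref{Mslow} gives
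\[
m\lesssim\Theta\|f\|_*+\big(\Theta^{-1/4}+\Theta/R\big)m.
\]
We fix $\Theta$ large and then take $R$ large. The last term is absorbed, and (ii) follows. In particular we have the Liouville property that $Hv=0$ and $\|v\|_M<\infty$ force $v$ to be constant.

\subsubsection*{Step 3: Solvability}
Let $\|f\|_*<\infty$. For $n\ge L$, let $\eta_n$ be a cut-off about the origin between $n$ and $2n$. Let $[z]_n$ be the mean of $z$ over $\hat Y\cap B_{2n}(0)$, and define
\[
\langle f_n,z\rangle:=\big\langle f,\eta_n(z-[z]_n)\big\rangle.
\]
The Poincar\'e inequality gives
\begin{equation}\label{fn}
|\langle f_n,z\rangle|\lesssim\|f\|_*(n/L)^{3/4}\|Dz\|.
\end{equation}
Now let $z$ be supported in a disc of radius $r$, with $L\le r\le n$. The Friedrichs inequality gives $\|D(\eta_nz)\|\lesssim\|Dz\|$ and $|[z]_n|\lesssim(r/n)^2\|Dz\|$. Since $\|D\eta_n\|\lesssim1$, we get
\[
|\langle f,\eta_nz\rangle|\lesssim\|f\|_*(r/L)^{3/4}\|Dz\|,\qquad
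|\langle f,\eta_n[z]_n\rangle|\lesssim\|f\|_*(r/n)^2(n/L)^{3/4}\|Dz\|.
\]
For $r\ge n$ we use~\eqref{fn} instead. It follows that $\|f_n\|_*\lesssim\|f\|_*$, and that $\langle f_n,z\rangle\to\langle f,z\rangle$ for each finitely supported $z$.

By (i), \eqref{fn} and the Lax--Milgram theorem, there is $v_n$ with $\|Dv_n\|<\infty$ and $Hv_n=f_n$. Then $\|v_n\|_M<\infty$, so that (ii) gives $\|v_n\|_M\lesssim\|f\|_*$. Normalize the $v_n$ to vanish at one atom. A subsequence converges pointwise to some $v$, which satisfies $\|v\|_M\lesssim\|f\|_*$ and $Hv=f$. This proves (iii). \qed

\section{Polycrystals}\label{s:poly}

\begin{proof}[Proof of Theorem~\ref{th:poly}]
Let $h:=1/\theta$. We round the incompatibility of the orientation field to lattice Burgers vectors, in such a way that the rounding errors cancel locally.

\subsubsection*{Step 1: Smoothing the orientation}
Set $G^0:=\phi_h*(\Id-Q_{-\alpha})$ and $\mu:=\curl G^0$. Then
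\begin{equation}\label{G0}
|G^0|\lesssim h^{-1},\qquad|\sym G^0|+|\nabla G^0|+h|\nabla^2G^0|\lesssim h^{-2}.
\end{equation}
Tile the plane with closed squares $\mS$ of side $h$, and call a square \emph{active} if $\dist(\mS,\Gamma)\le h$. On an inactive square, $G^0=\Id-Q_{-\alpha}$ is constant. A disc of radius $r\ge h$ meets $O(r/h)$ active squares.

\subsubsection*{Step 2: Rounding}
At each vertex $q$ of the tiling, choose a uniformly bounded representative $\pi(q)$ of $G^0(q)q$ modulo $\Lambda$. For an oriented edge $e$ from $q$ to $q'$, write
\[
\int_eG^0\,dx-\pi(q')+\pi(q)=n_e-\epsilon_e.
\]
Here $n_e$ is a point of $\Lambda$ nearest to the left-hand side, chosen so that it changes sign with the orientation. Then $|\epsilon_e|\lesssim1$. If $e$ belongs to an inactive square, the left-hand side lies in $\Lambda$, and so $\epsilon_e=0$. Summing counterclockwise around a square gives
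\begin{equation}\label{round}
b_\mS:=\sum_{e\subset\partial\mS}n_e=\int_\mS\mu+\sum_{e\subset\partial\mS}\epsilon_e.
\end{equation}
The vectors $b_\mS\in\Lambda$ are uniformly bounded, and they vanish on inactive squares. Since $0\in\calB$, there is $n_0\ge1$, depending only on $\Lambda$ and $\calB$, such that every $b_\mS$ is a sum of exactly $n_0$ elements of $\calB$.

In each active square we place these $n_0$ Burgers vectors at points $x_j$ in the middle third of a midline, spaced $L:=h/(3n_0)$ apart. Then {\bf S.1} holds, and $d\lesssim h$ on the active squares.

\subsubsection*{Step 3: The elastic field}
Let $x_e$ be the midpoint of $e$ and $x_\mS$ the center of $\mS$. For active $\mS$ define the vector-valued measure
\[
\nu_\mS:=\sum_{x_j\in\mS}b_j\delta_{x_j}-\mu\mathbf 1_\mS-\sum_{e\subset\partial\mS}\epsilon_e\,\phi_h(\cdot-x_e).
\]
It has total mass zero by~\eqref{round}. It has bounded total variation, it is supported in $B_{2h}(x_\mS)$, and its absolutely continuous part is $O(h^{-2})$. The edge terms cancel in pairs, so that $\sum_\mS\nu_\mS=\sum_jb_j\delta_{x_j}-\mu$.

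Let $G_\mS$ be the convolution of $\nu_\mS$ with the Volterra kernel $b\mapsto G_b$. Since $\nu_\mS$ has mass zero, $|G_\mS(x)|\lesssim h|x-x_\mS|^{-2}$ outside $B_{4h}(x_\mS)$. Inside this disc,
\[
G_\mS=\sum_{x_j\in\mS}G_{b_j}(\cdot-x_j)+O(1/h).
\]
Counting active squares in dyadic annuli about $x$ gives
\[
\sum_{\mS\text{ active}}\frac h{(h+|x-x_\mS|)^2}\lesssim\frac1{h+d(x)}.
\]
Hence $G^1:=\sum_\mS G_\mS$ converges in $L^1_{\rm loc}$ and satisfies
\begin{gather*}
\curl G^1=\sum_jb_j\delta_{x_j}-\mu,\qquad\Div\bbC G^1=0,\\
|G^1|\lesssim1/d,\qquad|G^1-G_{b_j}(\cdot-x_j)|\lesssim1/h\quad\text{on }B_{L/2}(x_j).
\end{gather*}
Interior regularity for this elliptic system on $B:=B_{d(x)/2}(x)$ shows that $G^1$ is smooth off $X$, with
\[
|\nabla G^1(x)|\lesssim d(x)^{-1}\sup_B|G^1|+\sup_B|\mu|+d(x)\sup_B|\nabla\mu|\lesssim d(x)^{-2}.
\]
The last step uses~\eqref{G0} and the fact that $\mu$ vanishes on $B$ unless $d(x)\lesssim h$.

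\subsubsection*{Step 4: Admissibility and orientation}
Take $G:=G^0+G^1$ and $\sigma:=\bbC G^1$. Step~3 and~\eqref{G0} give {\bf S.2} and $|\nabla G|\lesssim d^{-2}$. Where $d\ge L^{1/4}$, Taylor expansion gives
\[
\Sigma(\Id-G)-\sigma=\Sigma(\Id-G^0)+O\big((h^{-1}+|G^1|)|G^1|\big).
\]
On inactive squares $\Id-G^0$ is a rotation, so the first term on the right vanishes. On active squares this term is $\bbC\sym G^0+O(h^{-2})=O(h^{-2})$, and there $h^{-2}\lesssim(dL)^{-1}$. This proves {\bf S.3}. The state is therefore $(A,L)$-admissible with $A$ independent of $\theta$, and Theorem~\ref{th:main} applies for small $\theta$.

Finally let $t=\dist(x,\Gamma)\ge Ch$ with $C$ large. On $B_{3t/4}(x)$ we have $d\gtrsim t$ and $\nabla\hat\psi=Q_{-\alpha(x)}-G^1$. Hence $y^\rho-y=Q_{\alpha(x)}\rho+O(1/t)$ for $y\in\hat Y\cap B_{t/2}(x)$. By~\eqref{error}, the left-hand side of~\eqref{orient} is at most a multiple of
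\[
t^{-2}+t^{-2}(t/L)^{3/2}\lesssim\theta^2(\theta t)^{-1/2}.\qedhere
\]
\end{proof}

\section{Conclusion}

We have shown that, in two dimensions, the stability of isolated dislocations implies the existence of stable small-angle polycrystals, including infinite grain boundaries of every small angle and every inclination. For nearest-neighbor pair potentials on the triangular lattice no further hypothesis is needed. The essential step was the norm equivalence of Section~\ref{s:norm}, whose constants do not depend on the number of dislocations.

Three limitations remain. The threshold $\theta^*$ depends on $A_0$, so tilings of the whole plane by grains of bounded size are not covered. For general potentials Assumption~\ref{A3} remains a hypothesis, and the dislocations with which we verify it have hollow cores. In three dimensions, general grain boundaries contain dislocation junctions, which our argument does not address.

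\appendix
\section{Dislocations with Hollow Cores}\label{a:hollow}

Here we prove Theorem~\ref{th:hollow}. We remove a large disc from the core, so that the strain is small everywhere. The physical idea of a hollow core is due to Frank~\cite{Fr}. We use the equilateral triangulation of $\Lambda$, and in this appendix $\rho$ ranges over the six vectors of length $a$.

Assumption~\ref{A1} is clear, and $p'(a)=0$ gives $W'(\Id)=0$ and $\delta\calE(\Lambda)=0$. With $k:=p''(a)/a^2$ we have
\[
\bbC G=\frac k2\sum_\rho(\rho\cdot G\rho)\,\rho\otimes\rho,\qquad\bbC G:G\gtrsim|\sym G|^2.
\]
Since every bond belongs to two triangles, $\langle\delta^2\calE(\Lambda)v,v\rangle=\calC(Pv,Pv)$. Korn's inequality now gives Assumption~\ref{A2}.

Fix $b\in\Lambda$ and a large radius $\varrho$. Until the last paragraph, the constants are independent of $\varrho$. Let $E:=\{|x|>\varrho\}$, let $\calT$ be the set of curved triangles of $\psi_b$ that meet $E$, and let $Z$ be the set of their vertices. A \emph{bond} is a pair $y,y^\rho$ of points of $Z$. We set
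\[
\|v\|_{\rm b}^2:=\sum_{\text{bonds}}|v(y^\rho)-v(y)|^2.
\]
By following paths in $E$ that avoid the vertices, we see that two triangles of $\calT$ at distance $t$ are joined by a chain of $O(1+t)$ triangles of $\calT$ in which consecutive ones share an edge. In particular, each triangle of $\calT$ is joined by a chain of bounded length to one contained in $E$.

\subsubsection*{Step 1: A discrete Korn inequality}
For $u\in H^1(E;\R^2)$ with bounded support we have
\begin{equation}\label{korn}
\|\nabla u\|_{L^2(E)}\lesssim\|\sym\nabla u\|_{L^2(E)}.
\end{equation}
To see this, scale to $\varrho=1$. Subtract an infinitesimal rigid motion by Korn's inequality on $\{1<|x|<2\}$, extend the difference into the disc, add the rigid motion back, and apply Korn's inequality in the plane.

Let $v$ have finite support in $Z$. On $T\in\calT$ we have $\nabla Pv=\mM_T+O(|\mM_T|/\varrho)$. If $T$ and $T'$ share an edge, then $\mM_T-\mM_{T'}$ has rank at most one, so it is controlled by its symmetric part. The chains and~\eqref{korn} therefore give
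\[
\|v\|_{\rm b}^2\lesssim\sum_{T\in\calT}|\mM_T|^2\lesssim\sum_{T\in\calT}\big(|\sym\mM_T|^2+\varrho^{-2}|\mM_T|^2\big).
\]
For large $\varrho$ the last term is absorbed. The three edges of $T$ determine $\sym\mM_T$, and hence
\begin{equation}\label{dkorn}
\|v\|_{\rm b}^2\lesssim\sum_{\text{bonds}}\big|\rho\cdot\big(v(y^\rho)-v(y)\big)\big|^2.
\end{equation}

\subsubsection*{Step 2: An approximate equilibrium}
Since $\Div\bbC G_b=0$ on the whole plane, $\bbC G_b$ exerts no net force on the unit circle. By~\eqref{korn} and the Lax--Milgram theorem, there is $u_1$ on $\{|x|>1\}$ with $\nabla u_1\in L^2$ such that $\bbC(G_b+\nabla u_1)$ is divergence free and has zero traction on the circle. Elliptic regularity shows that $u_1$ is smooth up to the circle and that $|\nabla^iu_1|\lesssim|x|^{-i}$ for $i=1,2$.

Extend $u_1$ smoothly into the disc, and set $u:=u_1(\cdot/\varrho)$ and $G:=G_b+\nabla u$. Then $\|u\|_{\rm b}<\infty$, and $|G|+|x||\nabla G|\lesssim1/|x|$ for $|x|\ge\varrho/2$. Moreover,
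\begin{equation}\label{free}
\int_E\bbC G:\nabla\chi=0\quad\text{for all Lipschitz $\chi$ with bounded support.}
\end{equation}
The bond vectors of $Z+u$ are $\rho+G(y)\rho+O(|y|^{-2})$.

Let $\calE_{\rm b}$ be the sum of $p$ over the bonds only. With $t_\rho:=\frac k2(\rho\cdot G\rho)\rho$ we have $\sum_\rho t_\rho\otimes\rho=\bbC G$ and
\[
\langle\delta\calE_{\rm b}(Z+u),v\rangle=\sum_{y,\,y^\rho\in Z}\big(t_\rho(y)+O(|y|^{-2})\big)\cdot\big(v(y^\rho)-v(y)\big).
\]
We cut off $t_\rho$ in a layer of bounded width along $\partial E$ and apply~\eqref{sumP}, in which $q_\rho=\rho+O(1/|x|)$. The error terms are $O(|x|^{-2})$ in the bulk. They are $O(1/\varrho)$ in the layer, which has area $O(\varrho)$. The main term vanishes by~\eqref{free}, and so
\begin{equation}\label{hres}
|\langle\delta\calE_{\rm b}(Z+u),v\rangle|\lesssim\varrho^{-1/2}\|v\|_{\rm b}.
\end{equation}

\subsubsection*{Step 3: Correction}
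The Hessian of $\calE_{\rm b}$ at $Z+u$ is
\[
k\sum_{\text{bonds}}\big|\rho\cdot\big(v(y^\rho)-v(y)\big)\big|^2+O(1/\varrho)\|v\|_{\rm b}^2.
\]
It is uniformly coercive by~\eqref{dkorn}, and it is Lipschitz continuous on a fixed ball in the norm $\|\cdot\|_{\rm b}$. We apply the contraction argument of Section~\ref{s:err} in the completion of the finitely supported displacements under this norm. By~\eqref{hres} it gives, for large $\varrho$, a displacement $v$ with $\|v\|_{\rm b}\lesssim\varrho^{-1/2}$ such that $Y_b:=Z+u+v$ is a critical point of $\calE_{\rm b}$ with coercive Hessian.

The chains show that $u+v$ has Lipschitz constant $O(\varrho^{-1/2})$ on $Z$. Atoms that do not form a bond are therefore at least $\sqrt3\,a-O(\varrho^{-1/2})>\rc$ apart in $Y_b$. Hence $\calE$ and $\calE_{\rm b}$ have the same variations at $Y_b$.

Now fix $\varrho$. Then $Z$ and $Y_b$ are configurations, $Z$ agrees with $\psi_b^{-1}(0)$ in $E$, and $\|\cdot\|_{\rm b}$ is equivalent to $\|D\cdot\|$. Thus $Y_b$ is a stable dislocation, with $Z_b=Z$ and $u_b=u+v$. \qed

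\section{Notation}\label{a:not}
\begin{itemize}
\item $B_r(x)$ --- open disc of radius $r$ about $x$.
\item $Dv$, $\|Dv\|_U$ --- finite difference stencil and its $\ell^2$ norm over $U$.
\item $\|\cdot\|_M$, $\|\cdot\|_*$ --- Morrey norms of displacements and of forces.
\item $I$, $P$ --- smooth quasi-interpolant and nodal interpolant.
\item $g^\sharp$ --- supremum of $|g|$ over discs of bounded radius.
\item $\Sigma$, $\bbC$, $\calC$ --- Cauchy stress, elasticity tensor and its bilinear form.
\item $G_b$, $\psi_b$, $Y_b$ --- Volterra field, its phase and a stable dislocation.
\item $X$, $d$, $L$ --- dislocation positions, distance to them and their separation.
\item $R$, $\ell$, $K$, $s$ --- the lengths $L^{1/8}$, $L^{1/4}$, $L^{3/8}$ and $L^{1/2}$.
\item $\hat Y$, $H$ --- coupled configuration and its Hessian.
\end{itemize}

\end{document}
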